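\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tP}{\widetilde{\mathcal{P}}}
\newcommand{\ta}{\widetilde{\alpha}}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Rep}{Rep}
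\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alt}{Alt}

\title[Embedding Problems for Perverse Sheaves]{Embedding Problems with Finite Kernel for Perverse Sheaves on Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine which embedding problems with finite kernel are solvable for the Tannaka groups of perverse sheaves and holonomic $\mathcal{D}$-modules on a complex abelian variety. In particular, every connected finite cover of a connected Tannaka group is again a Tannaka group. This settles a problem posed by Kr\"amer.
\end{abstract}

\section{Introduction}

Let $A$ be a complex abelian variety. Modulo negligible objects, the perverse sheaves on $A$ form a Tannakian category under convolution, and so do the holonomic $\cD_A$-modules (\cite{KW15}, \cite{Kra22}). Thus every such object $M$ has a Tannaka group $G(M)$. The group of components $G(M)/G(M)^{\circ}$ is understood by the work of R. Weissauer \cite{Wei12} and T. Kr\"amer \cite{Kra22}. Much less is known about the identity component.

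A basic question about it is an embedding problem. Given an isogeny $\beta\colon \tG \to G(M)$, is $\tG$ the Tannaka group of an object $\widetilde{M}$ from which $M$ is obtained by tensor operations? For the theta divisor of a non-hyperelliptic Jacobian the answer is yes: the group is $\mathrm{SL}_{2g-2}/\mu_{g-1}$, and the curve realizes $\mathrm{SL}_{2g-2}$. In general no geometric candidate for $\widetilde{M}$ is available.

The strongest general result known to us is \cite{Kra21}, Theorem 7. For connected reductive $\tG$ it shows that, after taking the direct image under multiplication by $\deg\beta$, the \emph{characteristic cycle} which $\widetilde{M}$ would have does exist. Kr\"amer leaves open whether $\tG$ belongs to any holonomic module. He poses this as an inverse Galois problem and singles out the spin covers of the orthogonal groups of theta divisors. In terms of the Tannakian fundamental group $\Pi$ of the whole category, the question is whether $\Pi^{\circ}$ is simply connected. The analogous question for motivic Galois groups was raised by J.-P. Serre in \cite{Ser94}, \S 8.

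Our approach comes from S. Ernst's solution of iterative differential embedding problems (\cite{Ern11}, Sections 5--7), which builds on \cite{Mat01} and \cite{Obe03}. There the given extension is first made effective, that is, it is described by matrices with values in its Galois group. These matrices are lifted along $\beta$, and the Frattini property makes the resulting solution proper. A general finite kernel is handled by separating the identity component from the finite group of components.

Here the matrices are the transition functions of the principal bundle which Kr\"amer \cite{Kra22} obtains from the Fourier--Mukai transform. The obstruction to lifting them is topological. The new difficulty is that the lifted bundle has no evident reason to come from a holonomic module. We prove that it does, by adapting S. Langton's semistable reduction \cite{Lan75} to the divisor at infinity of the moduli space of rank one connections. This leads to the following result, in which $[e]$ denotes multiplication by $e$ on $A$.

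\medskip

\textbf{Theorem:} \textit{Let $M$ be a perverse sheaf or a holonomic $\cD$-module on a complex abelian variety $A$, with connected Tannaka group $G$. Let $\beta\colon \tG \to G$ be an isogeny of connected linear algebraic groups whose kernel $Z$ has exponent $e$. Then the embedding problem given by $M$ and $\beta$ has a proper solution if and only if a certain class in $H^2(\widehat{A},Z)$ vanishes. The embedding problem given by $[e]_*M$ and $\beta$ always has a proper solution. In particular, $\tG$ is a Tannaka group on $A$.}

\medskip

No semisimplicity is assumed. Theorem \ref{thm finite} gives a criterion for all embedding problems with finite kernel, including those with non-connected groups. In the last section we deduce that $\Pi^{\circ}$ is simply connected, and we obtain the spinor sheaves of theta divisors. We do not know whether $\widetilde{M}$ is of geometric origin whenever $M$ is.

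\section{Basics and Notation}

All varieties are defined over $\C$. We fix an abelian variety $A$ of dimension $g \ge 1$ and put $X := \widehat{A}$ and $V := H^0(A,\Omega^1_A)$, so that $T^*A = A \times V$. On every commutative group we write $[n]$ for multiplication by $n \geq 1$.

We call a coherent $\cD_A$-module $M$ \textbf{generically finite} if the general fibre of $\Char(M) \to V$ is finite, and \textbf{degenerate} if this fibre is empty. Both conditions define Serre subcategories. Holonomic modules are generically finite. By the index formula of \cite{FK00}, a holonomic module is degenerate if and only if it is negligible, i.e., its de Rham complex has Euler characteristic zero.

Let $\bH$ be the category of holonomic modules modulo negligible ones. With the convolution product it is a neutral Tannakian category (\cite{Kra22}, Theorem 1.2). Let $\bP$ be the corresponding quotient of the category of perverse sheaves with complex coefficients. By the Riemann--Hilbert correspondence, $\bP$ is a full tensor subcategory of $\bH$ which is closed under subquotients. We write $\Pi_{\bH}$ and $\Pi_{\bP}$ for the Tannakian fundamental groups, and $\Pi$ for either of them. The \textbf{Tannaka group} $G(M)$ of an object $M$ is the quotient of $\Pi$ belonging to the Tannakian subcategory $\langle M \rangle$ generated by $M$.

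\begin{thm} \label{thm comp}
Let $M \in \bH$.
\begin{enumerate}
\item If $G(M)$ is finite, then $M$ is a direct sum of skyscraper modules. In particular $M \in \bP$.
\item The tensor functor $[n]_*$ identifies $G([n]_*M)$ with a subgroup of finite index in $G(M)$. For suitable $n$ this subgroup is $G(M)^{\circ}$.
\end{enumerate}
\end{thm}
\begin{proof}
\cite{Kra22}, Theorem 1.5 and Corollary 1.6. For perverse sheaves this goes back to \cite{Wei12}.
\end{proof}

Let $Y$ be the moduli space of line bundles with flat connection on $A$. It is a commutative algebraic group and a $V$-torsor over $X$, and $H^0(Y,\cO_Y) = \C$ (\cite{Lau96}, Theorem 2.4.1). Let $S \to X$ be the $\PP^g$-bundle obtained by compactifying the fibres. The divisor at infinity is
\[
\Delta := S \setminus Y = X \times \PP ,
\]
where $\PP$ is the space of lines in $V$, and $\cO_S(\Delta)|_{\Delta}$ is the pullback of $\cO_{\PP}(1)$. For $\xi \in \PP(\C)$ we put $X_{\xi} := X \times \{\xi\}$. Thus $\cO_S(\Delta)$ is trivial on $X_{\xi}$. The map $[n]\colon Y \to Y$ extends to a finite \'etale map $S \to S$, which is a base change of $[n]\colon X \to X$ and equals $[n] \times \mathrm{id}$ on $\Delta$.

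Let $\cL$ be the Poincar\'e bundle on $A \times X$, and also its pullback to $A \times S$. On $A \times Y$ it carries the universal connection $\nabla$ in the direction of $A$. In a local trivialization $X_0 \times V$ of $Y$ we have $\nabla = \nabla_0 + v$, where $\nabla_0$ is defined over $X_0$ and $v$ is the tautological $1$-form. We write $p$ and $q$ for the projections to $A$ and to the other factor.

\begin{thm}[\textbf{Fourier--Mukai Transform}] \label{thm FM}
The direct image under $q$ of the relative de Rham complex of $p^*M \otimes \cL$ defines an equivalence
\[
\FM\colon D^b_{\mathrm{coh}}(\cD_A) \longrightarrow D^b_{\mathrm{coh}}(\cO_Y)
\]
with inverse $\cF \mapsto Rp_*(\cL^{-1} \otimes q^*\cF)[g]$. It is a tensor functor from convolution to the derived tensor product, and $\FM \circ\, [n]_* \cong [n]^* \circ \FM$.
\end{thm}
\begin{proof}
\cite{Lau96}, \S 3 and \cite{Rot96}. See also \cite{Sch15} and \cite{Kra22}.
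\end{proof}

A vector bundle on $X$ is called \textbf{homogeneous} if it is an iterated extension of line bundles in $\Pic^0(X)$. Mukai's transform for $\cO$-modules exchanges sheaves of finite length on $A$ and homogeneous bundles on $X$, and it takes the length to the rank \cite{Muk81}.

\begin{prop} \label{prop rees}
Let $M$ be a coherent $\cD_A$-module with a good filtration $F$. Then $\FM(M)$ extends to a complex $\overline{C} \in D^b_{\mathrm{coh}}(\cO_S)$ with the following property. For $0 \neq v \in V$ and $\xi = [v]$, the derived restriction of $\overline{C}$ to $X_{\xi}$ is Mukai's transform of the derived restriction of $\gr^F M$ to $A \times \{-v\}$.
\end{prop}
\begin{proof}
This is the generalized Fourier--Mukai transform of the Rees module of $(M,F)$; see \cite{Sch15}, \S\S 9--12. It is a $\mathbb{G}_m$-equivariant coherent complex on the vector bundle over $X$ which parametrizes $\lambda$-connections. It restricts to $\FM(M)$ for $\lambda = 1$, and to the transform of $\gr^F M$ relative to $V$ for $\lambda = 0$. The variety $S$ is the projectivization of this vector bundle, with $\Delta = \{\lambda = 0\}$, so the complex descends to $S$. This descent is also used in \cite{Yun26}.
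\end{proof}

Degrees and slope semistability on $X$ refer to a fixed ample line bundle.

\begin{thm} \label{thm simpson}
Let $\cF$ be a torsion-free, slope semistable sheaf of rank $m$ on $X$ with $\ch(\cF) = m$ in $H^*(X,\mathbb{Q})$. Then $\cF$ is a homogeneous vector bundle.
\end{thm}
\begin{proof}
The sheaf $\cF$ has the Hilbert polynomial of $\cO_X^m$. By \cite{Sim92}, Theorem 2, it is therefore an iterated extension of stable vector bundles with vanishing Chern classes. These come from irreducible unitary representations of $\pi_1(X)$ (\cite{Sim92}, Theorem 1). Since $\pi_1(X)$ is abelian, they are line bundles in $\Pic^0(X)$.
\end{proof}

\section{Embedding Problems}

\begin{defn}
An \textbf{embedding problem} $\cE(\alpha,\beta)$ consists of epimorphisms $\alpha\colon \Pi \to G$ and $\beta\colon \tG \to G$, where $G$ and $\tG$ are linear algebraic groups. Its \textbf{kernel} is $\ker(\beta)$. A \textbf{solution} is a homomorphism $\ta\colon \Pi \to \tG$ with $\beta \circ \ta = \alpha$. It is \textbf{proper} if it is an epimorphism. The embedding problem given by an object $M$ and $\beta$ is the one in which $\alpha$ is the quotient map $\Pi \to G(M)$.
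\end{defn}

A proper solution amounts to an object $\widetilde{M}$ with $G(\widetilde{M}) \cong \tG$ and $M \in \langle \widetilde{M} \rangle$, such that the inclusion $\langle M \rangle \subseteq \langle \widetilde{M} \rangle$ induces $\beta$. To find a solution it suffices to lift $\alpha$ up to conjugation, because $\tG(\C) \to G(\C)$ is surjective.

\begin{lemma} \label{lem frattini}
Let $\ta$ be a solution of an embedding problem with finite kernel. Then $\ta$ is proper if and only if $\Pi \to \tG/\tG^{\circ}$ is surjective. In particular, if $\tG$ is connected, then every solution is proper.
\end{lemma}
\begin{proof}
The image of $\ta$ is a closed subgroup which maps onto $G$. So it has the same dimension as $\tG$ and contains $\tG^{\circ}$.
\end{proof}

Thus isogenies of connected groups are Frattini-epimorphisms in the sense of \cite{Ern11}. The next proposition allows us to ignore the regularity of the modules that we construct.

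\begin{prop} \label{prop regular}
Let $\cE(\alpha,\beta)$ be an embedding problem for $\Pi_{\bP}$ with finite kernel, and let $\rho\colon \Pi_{\bH} \to \Pi_{\bP}$ be the natural epimorphism. Then $\cE(\alpha,\beta)$ has a (proper) solution if and only if $\cE(\alpha \circ \rho,\beta)$ has one.
\end{prop}
\begin{proof}
A (proper) solution of the first problem gives one of the second by composition with $\rho$.

Conversely, the analytic de Rham functor is exact from all holonomic modules to perverse sheaves. It commutes with exterior products and with proper direct images (\cite{HTT08}, Sections 4.6 and 4.7), and it preserves negligible objects. So it induces an exact tensor functor $\DR\colon \bH \to \bP$ which is the identity on $\bP$. Choose a fibre functor $\omega$ on $\bP$ and use $\omega \circ \DR$ on $\bH$. We obtain a homomorphism $s\colon \Pi_{\bP} \to \Pi_{\bH}$ with $\rho \circ s = \mathrm{id}$.

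If $\ta$ solves $\cE(\alpha \circ \rho,\beta)$, then $\ta \circ s$ solves $\cE(\alpha,\beta)$. By Theorem \ref{thm comp} (1), the map $\Pi_{\bH} \to \tG/\tG^{\circ}$ factors through $\rho$. Hence $\ta$ and $\ta \circ s$ have the same image in $\tG/\tG^{\circ}$, and Lemma \ref{lem frattini} finishes the proof.
\end{proof}

\section{Effective Embedding Problems}

In this section we describe $\bH$ by vector bundles, and homomorphisms $\Pi_{\bH} \to G$ by principal bundles.

\begin{defn}
A closed subset of $Y$ is \textbf{thin} if its closure in $S$ is disjoint from $X_{\xi}$ for some $\xi$, and hence for general $\xi$. An open subset of $Y$ is \textbf{large} if its complement is thin.

We denote by $\bB$ the category of vector bundles on large open sets, where morphisms may be defined on smaller large open sets. A sequence in $\bB$ is \textbf{exact} if it is exact on some large open set.

We call $\cV \in \bB$ \textbf{admissible} if it agrees on a large open set with a coherent sheaf $\overline{\cV}$ on $S$ such that, for general $\xi$, the sheaf $\overline{\cV}$ is locally free near $X_{\xi}$ and $\overline{\cV}|_{X_{\xi}}$ is homogeneous.
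\end{defn}

Finite unions of thin sets are thin. After passing to the double dual, we may always take $\overline{\cV}$ to be reflexive.

\begin{lemma} \label{lem thin}
A thin set has codimension at least two. Hence for every large open set $U$ and every finite abelian group $Z$ we have $\pi_1(U(\C)) = \pi_1(X(\C))$ and $H^2(U(\C),Z) = H^2(X(\C),Z)$.
\end{lemma}
\begin{proof}
Suppose that $\Sigma$ is a thin prime divisor. Then $\cO_S(\overline{\Sigma})$ is the tensor product of some $\cO_S(d\Delta)$ with the pullback of a line bundle $L$ on $X$. Restricting to an $X_{\xi}$ disjoint from $\overline{\Sigma}$, we see that $L$ is trivial. So $\Sigma$ is the zero divisor of a regular function on $Y$, which contradicts $H^0(Y,\cO_Y) = \C$. The second claim follows because $Y \setminus U$ has real codimension at least four and $Y \to X$ is a homotopy equivalence.
\end{proof}

\begin{lemma} \label{lem forward}
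Let $M$ be a generically finite $\cD_A$-module. Then on a large open set $\FM(M)$ is a vector bundle $\Phi(M)$ in degree zero, and $\Phi(M)$ is admissible. The functor $\Phi$ is exact, and $\Phi(M) = 0$ if and only if $M$ is degenerate.
\end{lemma}
\begin{proof}
Choose a good filtration and let $\overline{C}$ be as in Proposition \ref{prop rees}. By generic flatness, for general $v$ the derived restriction of $\gr^F M$ to $A \times \{-v\}$ is a sheaf of finite length. It vanishes exactly when $M$ is degenerate. So for general $\xi$ the derived restriction of $\overline{C}$ to $X_{\xi}$ is a homogeneous bundle in degree zero.

By Nakayama's lemma, $\overline{C}$ is a vector bundle in degree zero near $X_{\xi}$. The closed subset of $Y$ on which it is not of this form is therefore thin, and we can take $\overline{\cV} = \mathcal{H}^0(\overline{C})$. Exactness follows from the long exact cohomology sequence.
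\end{proof}

\begin{lemma} \label{lem backward}
Let $\cF$ be a coherent sheaf on $S$ without nonzero sections supported on $\Delta$. Suppose that $\cF|_{X_{\xi}}$ is a homogeneous bundle for general $\xi$. Then all cohomology modules of $\FM^{-1}(\cF|_Y)$ are generically finite. If $\cF|_{X_{\xi}} = 0$ for general $\xi$, they are degenerate.
\end{lemma}
\begin{proof}
Fix $i$. The cohomology module $M := R^ip_*(\cL^{-1} \otimes q^*\cF|_Y)$ is the direct limit of the coherent $\cO_A$-modules
\[
N_k := R^ip_*\big(\cL^{-1} \otimes q^*\cF(k\Delta)\big), \qquad k \ge 0 .
\]
Let $F_kM$ be the image of $N_k$. Let $\theta \in V^*$ be an invariant vector field on $A$. By the local form of $\nabla$, the operator $\nabla_{\theta}$ maps $\cL^{-1} \otimes q^*\cF(k\Delta)$ into $\cL^{-1} \otimes q^*\cF((k+1)\Delta)$. On the successive quotients it acts, up to sign, as multiplication by $\theta \in H^0(\PP,\cO(1))$.

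The cokernel of $N_{k-1} \to N_k$ embeds into
\[
T_k := R^ip_*\big(\cL^{-1} \otimes q^*(\cF|_{\Delta} \otimes \cO_{\PP}(k))\big).
\]
So $\bigoplus_{k \ge 1} \gr^F_k M$ is a subquotient of the graded $\cO_A \otimes \mathrm{Sym}(V^*)$-module $\bigoplus_{k \ge 1} T_k$. By Serre's finiteness theorem the latter is finitely generated. Its associated sheaf $\mathcal{T}$ on $A \times \PP$ is the $i$-th direct image of $\cL^{-1} \otimes q^*\cF|_{\Delta}$ along $A \times X \times \PP \to A \times \PP$.

Thus $F$ is a good filtration, and outside the zero section $\Char(M)$ lies in the cone over the support of $\mathcal{T}$. By generic base change, for general $\xi$ the sheaf $\mathcal{T}|_{A \times \{\xi\}}$ is a cohomology sheaf of the inverse Mukai transform of $\cF|_{X_{\xi}}$. So it has finite support, and it vanishes if $\cF|_{X_{\xi}}$ does.
\end{proof}

For $g > 1$ a generically finite module need not be holonomic. This is repaired by a standard duality argument.

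\begin{lemma} \label{lem holonomic}
Let $M$ be a generically finite $\cD_A$-module. Then there are a holonomic module $N$ and a morphism $N \to M$ with degenerate kernel and cokernel.
\end{lemma}
\begin{proof}
Let $\mathbb{D}$ be the duality on $D^b_{\mathrm{coh}}(\cD_A)$. Up to the change from right to left modules, $\mathcal{H}^{j-g}(\mathbb{D}M) = \mathcal{E}xt^j(M,\cD_A)$. This module has a good filtration whose associated graded module is a subquotient of $\mathcal{E}xt^j(\gr^F M,\cO_{T^*A})$. Its characteristic variety therefore lies in $\Char(M)$ and has codimension at least $j$ (\cite{HTT08}, Section 2.6 and Appendix D). In particular it vanishes for $j > g$ and is holonomic for $j = g$. We also see that $\mathbb{D}$ preserves complexes with degenerate cohomology.

Over a dense open subset of $V$ the support of $\gr^F M$ has codimension at least $g$, so $\mathcal{E}xt^j(\gr^F M,\cO_{T^*A})$ vanishes there for $j < g$. Hence the cone of the truncation map $\mathbb{D}M \to \mathcal{H}^0(\mathbb{D}M)$ has degenerate cohomology. Dualizing this map gives the claim, with the holonomic module $N := \mathbb{D}\mathcal{H}^0(\mathbb{D}M)$.
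\end{proof}

\begin{thm} \label{thm equivalence}
The functor $\Phi$ is a tensor equivalence from $\bH$ to the full subcategory of admissible bundles in $\bB$. It preserves and reflects exactness. In particular, direct summands of admissible bundles are admissible.
\end{thm}
\begin{proof}
By Lemma \ref{lem forward} and Theorem \ref{thm FM}, $\Phi$ induces an exact tensor functor on $\bH$ which kills no nonzero object. So it is faithful and reflects exactness.

Let $C$ be a complex with generically finite cohomology modules. By Lemma \ref{lem forward} and the hypercohomology spectral sequence, we have a natural isomorphism
\begin{equation*} \tag{$\ast$}
\mathcal{H}^0(\FM(C)) \cong \Phi(\mathcal{H}^0(C))
\end{equation*}
on a large open set.

\emph{1. Every admissible bundle $\cV$ lies in the essential image:} Take $\overline{\cV}$ reflexive and put $C := \FM^{-1}(\overline{\cV}|_Y)$. By Lemma \ref{lem backward} and $(\ast)$ we have $\cV \cong \Phi(\mathcal{H}^0(C))$. By Lemma \ref{lem holonomic} we may replace $\mathcal{H}^0(C)$ by a holonomic module.

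\emph{2. The functor is full:} Let $M_1$, $M_2$ be holonomic and let $f\colon \Phi(M_1) \to \Phi(M_2)$ be defined on a large open set $U$. The category $D^b_{\mathrm{coh}}(\cO_U)$ is the quotient of $D^b_{\mathrm{coh}}(\cO_Y)$ by the complexes supported on $Y \setminus U$. By Theorem \ref{thm FM}, $f$ is therefore induced by a diagram $M_1 \leftarrow C \rightarrow M_2$ in $D^b_{\mathrm{coh}}(\cD_A)$, where the cone $C'$ of the left arrow has a transform with thin support.

Each cohomology sheaf of $\FM(C')$ extends to a coherent sheaf on $S$ which has no sections supported on $\Delta$ and vanishes near a general $X_{\xi}$. By Lemma \ref{lem backward}, $C'$ has degenerate cohomology. So $C$ has generically finite cohomology, and $\mathcal{H}^0(C) \to M_1$ has degenerate kernel and cokernel. Choose $N \to \mathcal{H}^0(C)$ as in Lemma \ref{lem holonomic}. Then $M_1 \leftarrow N \rightarrow M_2$ is a morphism in $\bH$, and by $(\ast)$ it induces $f$.

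The last claim holds because idempotents split in $\bH$.
\end{proof}

\begin{defn}
Let $G$ be a linear algebraic group. A \textbf{$G$-bundle} is an algebraic $G$-torsor $\cP$ over a large open set, considered up to restriction to smaller large open sets. For $W \in \Rep(G)$ we write $\cP(W)$ for the associated vector bundle. We call $\cP$ \textbf{admissible} if all $\cP(W)$ are admissible.
\end{defn}

The next proposition says that every embedding problem is effective. That a holonomic module yields a principal bundle is due to Kr\"amer (\cite{Kra22}, Theorem 1.4). We include the argument because we need the bundle on a large open set.

\begin{prop} \label{prop effective}
Conjugacy classes of homomorphisms $\alpha\colon \Pi_{\bH} \to G$ correspond bijectively to isomorphism classes of admissible $G$-bundles $\cP_{\alpha}$, in such a way that $\cP_{\alpha}(W) \cong \Phi(\alpha^*W)$. This is compatible with homomorphisms of groups. The total space of $\cP_{\alpha}$ is connected if and only if $\Pi_{\bH} \to G/G^{\circ}$ is surjective.
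\end{prop}
\begin{proof}
Conjugacy classes of homomorphisms are the same as isomorphism classes of exact tensor functors $\Rep(G) \to \bH$. By Theorem \ref{thm equivalence}, an admissible $G$-bundle defines such a functor.

Conversely, let $\eta := \Phi \circ \alpha^*$. Call a scheme point $y \in Y$ essential if it lies in every large open set. A closed set without essential points is thin, since each of its generic points lies in a thin set. At an essential point $y$ the stalks of $\eta$ form a fibre functor over $\cO_{Y,y}$, and so they define a $G$-torsor over this ring (\cite{DM82}, Theorem 3.2).

Let $W_0$ be a faithful representation and let $\mathrm{Fr}$ be the frame bundle of $\eta(W_0)$. The torsor at the generic point of $Y$ is a rational section of $\mathrm{Fr}/G$. This section is regular at every essential point, hence on a large open set, where it defines a $G$-torsor $\cP_{\alpha}$. For each $W$, the generic identification of $\cP_{\alpha}(W)$ with $\eta(W)$ is an isomorphism at all essential points, hence in $\bB$. In the same way an isomorphism of tensor functors gives an isomorphism of $G$-bundles.

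Finally, put $\Gamma := G/G^{\circ}$. By Theorem \ref{thm equivalence}, the algebra of regular functions on $\cP_{\alpha}/G^{\circ}$ is the space of $\Pi_{\bH}$-invariants in the regular representation of $\Gamma$. So it is a finite-dimensional reduced $\C$-algebra. Its dimension equals both the number of components of $\cP_{\alpha}$ and the index of the image of $\Pi_{\bH}$ in $\Gamma$.
\end{proof}

For a homomorphism $\alpha\colon \Pi_{\bP} \to G$ we put $\cP_{\alpha} := \cP_{\alpha \circ \rho}$.

\section{Tensor Roots of Admissible Bundles}

The following theorem is the main step. The sequence of elementary modifications in its proof is that of Langton \cite{Lan75}. We cannot quote his theorem, since a neighbourhood of $X_{\xi}$ in $S$ is not a family over a disc. The admissible tensor power takes the place of his semistable generic fibre.

\begin{thm} \label{thm root}
Let $\cV \in \bB$. If $\cV^{\otimes r}$ is admissible for some $r \ge 1$, then $\cV$ is admissible.
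\end{thm}
\begin{proof}
Let $\cV$ have rank $m > 0$ on the large open set $U$. After shrinking $U$, there is a reflexive sheaf $\cW$ on $S$ with $\cW|_U = \cV^{\otimes r}$ which, for general $\xi$, is locally free near $X_{\xi}$ with homogeneous restriction.

Let $R$ be the local ring of $S$ at the generic point of $\Delta$, with uniformizer $t$. Let $K$ be the function field of $\PP$ and let $X_K$ be the generic fibre of $\Delta \to \PP$. The line bundle $\cO_S(\Delta)$ is trivial on $X_K$.

By a \emph{model} we mean a reflexive sheaf $E$ on $S$ with $E|_U = \cV$. Models exist. The restriction $E|_{\Delta}$ of a model is torsion-free, and so is $E_K := E|_{X_K}$. For general $\xi$ the sheaf $E_{\xi} := E|_{X_{\xi}}$ is torsion-free and agrees with the derived restriction. We proceed in five steps.

\medskip
\emph{1. For every model $E$ and general $\xi$ we have $\ch(E_{\xi}) = m$. In particular $\deg E_K = 0$:}

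Let $S'$ be the complement in $S$ of the closure of $Y \setminus U$, and let $i\colon \Delta \cap S' \to S'$ be the inclusion. Then $S' \setminus \Delta = U$, and $S'$ contains $X_{\xi}$ for general $\xi$. The class $[E]^r - [\cW] \in K_0(S')$ vanishes on $U$. By the localization sequence it equals $i_*\gamma$ for some $\gamma$. Now
\[
i^*i_*\gamma = \big(1 - [i^*\cO_{S'}(-\Delta)]\big)\,\gamma
\]
restricts to zero on $X_{\xi}$. Hence $\ch(E_{\xi})^r = \ch(\cW|_{X_{\xi}}) = m^r$ in $H^*(X,\mathbb{Q})$. Comparing the lowest terms of positive degree gives $\ch(E_{\xi}) = m$.

\medskip
\emph{2. The sequence of modifications:}

Let $d(E) \ge 0$ be the maximal degree of a subsheaf of $E_K$. The sum of two subsheaves of degree $d(E)$ again has degree $d(E)$, so there is a largest such subsheaf $B(E)$. It is saturated, and every nonzero subsheaf of $E_K/B(E)$ has negative degree. Choose a model $E_0$ for which the pair
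\[
(d,b) := \big(d(E_0),\ \operatorname{rank} B(E_0)\big)
\]
is lexicographically minimal. We want to show that $d = 0$. Assume that $d > 0$. Then $0 < b < m$.

Given $E_n$, put $B_n := B(E_n)$. Let $Q_n$ be the torsion-free quotient of $E_n|_{\Delta}$ whose restriction to $X_K$ is $(E_n)_K/B_n$, and put $E_{n+1} := \ker(E_n \to Q_n)$. This sheaf is reflexive by the depth criterion, so it is a model. On $X_K$ we have an exact sequence
\begin{equation*} \tag{$\ast\ast$}
0 \longrightarrow (Q_n)_K \longrightarrow (E_{n+1})_K \longrightarrow B_n \longrightarrow 0 .
\end{equation*}
Suppose that $B_n$ has degree $d$ and rank $b$. By $(\ast\ast)$, a subsheaf of $(E_{n+1})_K$ has degree at most $d$, and equality forces it to inject into $B_n$. By the minimality of $(d,b)$, the sheaf $B_{n+1}$ again has degree $d$ and rank $b$. By induction this holds for all $n$, and each map $B_{n+1} \to B_n$ is an isomorphism at the generic point.

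\medskip
\emph{3. Let $L_n$ be the stalk of $E_n$ at the generic point of $\Delta$. There is a basis $e_1,\dots,e_m$ of the $t$-adic completion $\widehat{L}_0$ such that, for every $n$, the vectors}
\[
e_1,\ \dots,\ e_b,\ t^ne_{b+1},\ \dots,\ t^ne_m
\]
\emph{form a basis of $\widehat{L}_n$:}

The lattice $L_{n+1}$ is the preimage in $L_n$ of the generic stalk of $B_n$, which is a subspace of $L_n/tL_n$. A basis of $L_0$ adapted to $B_0$ has the required property for $L_0$ and $L_1$.

Suppose that a basis of $L_0$ has the property for $L_0,\dots,L_n$, where $n \ge 1$. The kernel of $L_n/tL_n \to L_{n-1}/tL_{n-1}$ is spanned by the $t^ne_j$ with $j > b$. By Step 2, the generic stalk of $B_n$ is a complement of this kernel. After adding suitable $R$-linear combinations of these $t^ne_j$ to $e_1,\dots,e_b$, the latter span the generic stalk of $B_n$. The new basis has the property for $L_0,\dots,L_{n+1}$. These bases converge $t$-adically, and the limit is as claimed.

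\medskip
\emph{4. We have $d = 0$:}

Antisymmetrization and a permutation of the factors give an injection
\[
\iota\colon (\textstyle\bigwedge^b \cV)^{\otimes r} \longrightarrow (\cV^{\otimes r})^{\otimes b}.
\]
Put $w := (e_1 \wedge \dots \wedge e_b)^{\otimes r}$. For $c \in \mathbb{Z}$ let $\cW' := (\cW^{\otimes b})^{\vee\vee}(c\Delta)$, and let $\Omega$ be its stalk at the generic point of $\Delta$. Choose $c$ such that $\iota(w) \in \widehat{\Omega} \setminus t\widehat{\Omega}$. Then choose $n \ge 1$ such that $\iota$ maps $t^n(\bigwedge^b L_0)^{\otimes r}$ into $t\Omega$.

By Step 3, the module $(\bigwedge^b \widehat{L}_n)^{\otimes r}$ has a basis consisting of $w$ and of elements of $t^n(\bigwedge^b \widehat{L}_0)^{\otimes r}$. So $\iota$ maps it into $\widehat{\Omega}$. Since $\cW'$ is reflexive and $Y \setminus U$ has codimension at least two, $\iota$ extends to a morphism $(\bigwedge^b E_n)^{\otimes r} \to \cW'$ on $S$.

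Restrict this morphism to $X_K$. At the generic point it is nonzero on $w$ and zero on all other basis vectors. These other vectors span the generic stalk of the kernel of the surjection
\[
(\textstyle\bigwedge^b (E_n)_K)^{\otimes r} \longrightarrow (\bigwedge^b B_{n-1})^{\otimes r}
\]
induced by $(\ast\ast)$. As $\cW'|_{X_K}$ is locally free, the morphism factors through this surjection, and then through the double dual. We obtain a nonzero morphism
\[
(\det B_{n-1})^{\otimes r} \longrightarrow \cW'|_{X_K}.
\]
Spread it out over an open subset of $\PP$. For general $\xi$ we get a nonzero morphism from a line bundle of degree $rd > 0$ to the homogeneous bundle $\cW'|_{X_{\xi}}$. This is impossible, so $d = 0$.

\medskip
\emph{5. Conclusion:}

By Steps 1 and 4, the sheaf $(E_0)_K$ is slope semistable. Slope semistability is preserved by field extensions and is open in flat families (\cite{Lan75}, \cite{Mar76}). So $(E_0)_{\xi}$ is slope semistable for general $\xi$. By Step 1 and Theorem \ref{thm simpson} it is a homogeneous bundle. Since it is also the derived restriction of $E_0$, the sheaf $E_0$ is locally free near $X_{\xi}$. Hence $\cV$ is admissible.
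\end{proof}

\section{Frattini-Embedding Problems}

Let $\beta\colon \tG \to G$ be an epimorphism with finite kernel, and let $\cP$ be a $G$-torsor over a large open set $U$. A \textbf{topological lift} of $\cP$ is a topological principal $\tG(\C)$-bundle $\tP$ over $U(\C)$, together with an isomorphism $\tP/\ker(\beta) \cong \cP(\C)$ of principal bundles.

\begin{lemma} \label{lem algebraic}
Every topological lift of $\cP$ comes from an algebraic $\tG$-torsor $\tP$ over $U$ with $\beta_*\tP \cong \cP$.
\end{lemma}
\begin{proof}
A topological lift is a finite covering of $\cP(\C)$. By the Riemann existence theorem (\cite{SGA1}, XII.5.1) it is a finite \'etale cover $\tP \to \cP$. The action of $\tG(\C)$ is a morphism from the cover $\tP \times \tG$ of $\cP \times \tG$ to the pullback of $\tP$ along the action map $\cP \times \tG \to \cP$. So it is algebraic by the same theorem. The map $\tP \times \tG \to \tP \times_U \tP$ is a bijective morphism of smooth varieties, hence an isomorphism.
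\end{proof}

\begin{prop} \label{prop connected}
Let $\beta\colon \tG \to G$ be an isogeny of connected groups and let $\tP$ be a $\tG$-bundle. If $\beta_*\tP$ is admissible, then $\tP$ is admissible.
\end{prop}
\begin{proof}
The kernel $Z$ of $\beta$ is central. Every representation of $\tG$ is therefore a direct sum of representations $W$ on which $Z$ acts by a character. If $e$ is the exponent of $Z$, then $W^{\otimes e}$ is a representation of $G$. So $\tP(W)^{\otimes e} = (\beta_*\tP)(W^{\otimes e})$ is admissible, and Theorem \ref{thm root} applies.
\end{proof}

Let $\cE(\alpha,\beta)$ be an embedding problem in which $\beta$ is an isogeny of connected groups with kernel $Z$. On a good open cover of $U(\C)$, choose transition functions $g_{ij}$ of $\cP_{\alpha}$ and continuous lifts $\widetilde{g}_{ij}$ to $\tG(\C)$ with $\widetilde{g}_{ji} = \widetilde{g}_{ij}^{-1}$. The products $\widetilde{g}_{ij}\widetilde{g}_{jk}\widetilde{g}_{ki}$ form a cocycle with values in $Z$. By Lemma \ref{lem thin} it defines a class
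\[
o(\alpha,\beta) \in H^2(X(\C),Z),
\]
which does not depend on $U$. We call it the \textbf{obstruction class}. It vanishes if and only if $\cP_{\alpha}$ has a topological lift.

\begin{thm} \label{thm frattini}
Let $\beta$ be an isogeny of connected groups. Then $\cE(\alpha,\beta)$ has a proper solution if and only if $o(\alpha,\beta) = 0$.
\end{thm}
\begin{proof}
By Proposition \ref{prop regular} we may assume that $\Pi = \Pi_{\bH}$. If $\ta$ is a solution, then $\cP_{\ta}$ lifts $\cP_{\alpha}$, so the obstruction class vanishes.

Conversely, suppose that it vanishes. By Lemma \ref{lem algebraic} there is a $\tG$-bundle $\tP$ with $\beta_*\tP \cong \cP_{\alpha}$. It is admissible by Proposition \ref{prop connected}. So it defines a solution by Proposition \ref{prop effective}, and this solution is proper by Lemma \ref{lem frattini}.
\end{proof}

\section{Embedding Problems with Finite Kernel}

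We now allow non-connected groups and non-central kernels. The group of components is split off by an isogeny of $Y$.

\begin{lemma} \label{lem isogeny}
A bundle $\cV \in \bB$ is admissible if and only if $[n]^*\cV$ is admissible.
\end{lemma}
\begin{proof}
The finite \'etale map $[n]\colon S \to S$ restricts to $[n]$ on each $X_{\xi}$. So images and preimages of thin sets are thin. For $L \in \Pic^0(X)$, both $[n]^*L$ and $[n]_*L$ are direct sums of line bundles in $\Pic^0(X)$. Hence $[n]^*$ and $[n]_*$ preserve admissibility. Since $\cV$ is a direct summand of $[n]_*[n]^*\cV$, the claim follows from Theorem \ref{thm equivalence}.
\end{proof}

\begin{thm} \label{thm finite}
Let $\cE(\alpha,\beta)$ be an embedding problem with finite kernel.
\begin{enumerate}
\item It has a solution if and only if $\cP_{\alpha}$ has a topological lift over some large open set.
\item It has a proper solution if and only if $\cP_{\alpha}$ has such a lift with connected total space.
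\end{enumerate}
\end{thm}
\begin{proof}
Again we may assume that $\Pi = \Pi_{\bH}$. A solution $\ta$ gives the lift $\cP_{\ta}$. By Proposition \ref{prop effective} and Lemma \ref{lem frattini}, this lift is connected if and only if $\ta$ is proper. In view of Lemma \ref{lem algebraic}, it remains to show that every $\tG$-bundle $\tP$ with $\beta_*\tP \cong \cP_{\alpha}$ is admissible.

The quotient $\tP/\tG^{\circ}$ is a finite \'etale cover of a large open set. By Lemma \ref{lem thin} it becomes trivial after pullback along some $[n]$. So $[n]^*\tP$ has a reduction $\cQ$ to $\tG^{\circ}$. Let $\beta^{\circ}\colon \tG^{\circ} \to G^{\circ}$ be the restriction of $\beta$. Then $\beta^{\circ}_*\cQ$ is a reduction of $[n]^*\cP_{\alpha}$ to $G^{\circ}$.

Every representation of $G^{\circ}$ is a direct summand of the restriction of a representation of $G$, namely of the induced one. So $\beta^{\circ}_*\cQ$ is admissible by Lemma \ref{lem isogeny} and Theorem \ref{thm equivalence}. By Proposition \ref{prop connected}, $\cQ$ is admissible. Thus $[n]^*\tP(W) = \cQ(W|_{\tG^{\circ}})$ is admissible for every $W \in \Rep(\tG)$, and we conclude with Lemma \ref{lem isogeny}.
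\end{proof}

\section{The Lifting Theorem}

Together with Theorem \ref{thm frattini}, the next result is the theorem stated in the introduction.

\begin{thm} \label{thm lifting}
Let $M$ be an object of $\bP$ or of $\bH$ with connected Tannaka group $G$. Let $\beta\colon \tG \to G$ be an isogeny of connected groups whose kernel $Z$ has exponent $e$. Then $G([e]_*M) = G$, and there is an object $\widetilde{M}$ of the same category with
\[
G(\widetilde{M}) \cong \tG \qquad \text{and} \qquad [e]_*M \in \langle \widetilde{M} \rangle ,
\]
such that the induced epimorphism $G(\widetilde{M}) \to G([e]_*M)$ is $\beta$.
\end{thm}
\begin{proof}
By Theorem \ref{thm comp} (2) we have $G([e]_*M) = G$. Let $\alpha$ and $\alpha_e$ be the epimorphisms $\Pi \to G$ belonging to $M$ and $[e]_*M$. By Theorem \ref{thm FM} we have $\cP_{\alpha_e} \cong [e]^*\cP_{\alpha}$. On
\[
H^2(X(\C),Z) = \mathrm{Hom}\big(\textstyle\bigwedge^2 H_1(X(\C),\mathbb{Z}),\,Z\big)
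\]
the map $[e]^*$ is multiplication by $e^2$, which is zero. Hence $o(\alpha_e,\beta) = 0$, and the claim follows from Theorem \ref{thm frattini}.
\end{proof}

If $G$ is reductive, then so is $\tG$, and $\widetilde{M}$ is semisimple. Every irreducible representation $W$ of $\tG$ is then realized by a simple perverse sheaf, respectively a simple holonomic module, of Euler characteristic $\dim W$. Their characteristic cycles provide cycles as in \cite{Kra21}, Theorem 7. We spell out the two cases considered there. Here $\delta_{\Theta}$ is the perverse intersection complex of a theta divisor, and $\Alt^k$ denotes exterior convolution powers.

\begin{cor} \label{cor theta}
Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g$. The following isomorphisms hold in $\bP$.
\begin{enumerate}
\item Suppose that $G(\delta_{\Theta}) = \mathrm{SO}_m$ with $m \ge 3$, and that $\delta_{\Theta}$ corresponds to the standard representation. Then there is a semisimple perverse sheaf $\mathcal{S}$ on $A$ of Euler characteristic $2^{\lfloor m/2 \rfloor}$ with $G(\mathcal{S}) = \mathrm{Spin}_m$ and
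\[
\mathcal{S} * \mathcal{S}^{\vee} \cong \bigoplus_k \Alt^k([2]_*\delta_{\Theta}).
\]
Here $k$ runs over $0,\dots,m$ if $m$ is even, and over the even numbers in this range if $m$ is odd.
\item Suppose that $g \ge 3$, that $G(\delta_{\Theta}) = \mathrm{SL}_{2g-2}/\mu_{g-1}$, and that $\delta_{\Theta}$ corresponds to $\bigwedge^{g-1}\C^{2g-2}$. Then there is a simple perverse sheaf $P$ on $A$ of Euler characteristic $2g-2$ with $G(P) = \mathrm{SL}_{2g-2}$ and
\[
\Alt^{g-1}(P) \cong [g-1]_*\delta_{\Theta}.
\]
\end{enumerate}
\end{cor}
\begin{proof}
Apply Theorem \ref{thm lifting} to the universal cover. In (1) take the object belonging to the full spin representation. Its endomorphism algebra is the Clifford algebra if $m$ is even, and the even Clifford algebra if $m$ is odd. In (2) take the object belonging to the standard representation.
\end{proof}

For example, by \cite{Kra21}, Theorem 4, part (1) applies with $m = 120$ to every smooth symmetric theta divisor on an abelian fivefold. We close with the consequence for the Tannakian fundamental group.

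\begin{cor} \label{cor fundamental}
Let $\Pi^{\circ} \to H$ be an epimorphism onto a linear algebraic group, and let $\widetilde{H} \to H$ be an isogeny of connected groups. Then the epimorphism lifts to an epimorphism $\Pi^{\circ} \to \widetilde{H}$. Consequently, the maximal pro-reductive quotient of $\Pi^{\circ}$ is the direct product of a pro-torus and of simply connected almost simple groups.
\end{cor}
\begin{proof}
The epimorphism factors through $G(M)^{\circ}$ for some $M$. Replacing $\widetilde{H}$ by the identity component of $\widetilde{H} \times_H G(M)^{\circ}$, we may assume that $H = G(M)^{\circ}$.

By Theorem \ref{thm comp} (2) and Theorem \ref{thm lifting}, there are an integer $n$ and an object $N$ such that $G([n]_*M) = H$, $G(N) = \widetilde{H}$ and $[n]_*M \in \langle N \rangle$, with the given isogeny as the induced map. Put $M' := M \oplus [n]^*N$. Since $N$ is a direct summand of $[n]_*[n]^*N$, we have
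\[
\langle [n]_*M \rangle \subseteq \langle N \rangle \subseteq \langle [n]_*M' \rangle .
\]
So $G([n]_*M') \to H$ factors through $\widetilde{H}$. By Theorem \ref{thm comp} (2), its restriction to the identity component is the natural map $G(M')^{\circ} \to G(M)^{\circ}$, up to conjugation by an element of $G(M')$ which accounts for the choice of fibre functors. Hence the natural map also factors through $\widetilde{H}$. The resulting lift $\Pi^{\circ} \to \widetilde{H}$ is surjective for reasons of dimension.

Every connected reductive group is the image under an isogeny of a product $T \times H'$, where $T$ is a torus and $H'$ is semisimple and simply connected. By the first claim, such products are cofinal among the reductive quotients of $\Pi^{\circ}$. An epimorphism between two of them maps the torus onto the torus. On the semisimple part it is the projection onto a product of some of the almost simple factors. Passing to the limit gives the second claim.
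\end{proof}

\begin{thebibliography}{99}
\bibitem[DM82]{DM82} Deligne, P., Milne, J.S.: \textit{Tannakian categories}. In: Hodge Cycles, Motives, and Shimura Varieties, Lecture Notes in Math. 900, Springer (1982)
\bibitem[Ern11]{Ern11} Ernst, S.: \textit{Iterative Differential Embedding Problems in positive Characteristic}. arXiv preprint (2011)
\bibitem[FK00]{FK00} Franecki, J., Kapranov, M.: \textit{The Gauss map and a noncompact Riemann--Roch formula for constructible sheaves on semiabelian varieties}. Duke Math. J. 104 (2000)
\bibitem[HTT08]{HTT08} Hotta, R., Takeuchi, K., Tanisaki, T.: \textit{$D$-Modules, Perverse Sheaves, and Representation Theory}. Birkh\"auser (2008)
\bibitem[Kra21]{Kra21} Kr\"amer, T.: \textit{Characteristic cycles and the microlocal geometry of the Gauss map, II}. J. Reine Angew. Math. 774 (2021). Numbering as in arXiv:1807.01929
\bibitem[Kra22]{Kra22} Kr\"amer, T.: \textit{Characteristic cycles and the microlocal geometry of the Gauss map, I}. Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022). Numbering as in arXiv:1604.02389
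\bibitem[KW15]{KW15} Kr\"amer, T., Weissauer, R.: \textit{Vanishing theorems for constructible sheaves on abelian varieties}. J. Algebraic Geom. 24 (2015)
\bibitem[Lan75]{Lan75} Langton, S.G.: \textit{Valuative criteria for families of vector bundles on algebraic varieties}. Ann. of Math. 101 (1975)
\bibitem[Lau96]{Lau96} Laumon, G.: \textit{Transformation de Fourier g\'en\'eralis\'ee}. arXiv:alg-geom/9603004 (1996)
\bibitem[Mar76]{Mar76} Maruyama, M.: \textit{Openness of a family of torsion free sheaves}. J. Math. Kyoto Univ. 16 (1976)
\bibitem[Mat01]{Mat01} Matzat, B.H.: \textit{Differential Galois Theory in Positive Characteristic}. IWR-Preprint 2001-35 (2001)
\bibitem[Muk81]{Muk81} Mukai, S.: \textit{Duality between $D(X)$ and $D(\hat{X})$ with its application to Picard sheaves}. Nagoya Math. J. 81 (1981)
\bibitem[Obe03]{Obe03} Oberlies, T.: \textit{Einbettungsprobleme in der Differentialgaloistheorie}. Dissertation, Heidelberg (2003)
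\bibitem[Rot96]{Rot96} Rothstein, M.: \textit{Sheaves with connection on abelian varieties}. Duke Math. J. 84 (1996); correction, ibid. 87 (1997)
\bibitem[Sch15]{Sch15} Schnell, C.: \textit{Holonomic $D$-modules on abelian varieties}. Publ. Math. IH\'ES 121 (2015)
\bibitem[Ser94]{Ser94} Serre, J.-P.: \textit{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}. In: Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994)
\bibitem[SGA1]{SGA1} Grothendieck, A.: \textit{Rev\^etements \'etales et groupe fondamental}. Lecture Notes in Math. 224, Springer (1971)
\bibitem[Sim92]{Sim92} Simpson, C.T.: \textit{Higgs bundles and local systems}. Publ. Math. IH\'ES 75 (1992)
\bibitem[Wei12]{Wei12} Weissauer, R.: \textit{Why certain Tannaka groups attached to abelian varieties are almost connected}. arXiv:1207.4039 (2012)
\bibitem[Yun26]{Yun26} Yun, Ze: \textit{Generic vanishing for Dolbeault cohomology of mixed Hodge modules on abelian varieties}. arXiv:2610.22678 (2026)
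\end{thebibliography}

\end{document}
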